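\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\def\C{\mathbb C}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\E{\mathbb E}
\def\OO{\mathcal O}\def\PP{\mathcal P}\def\bbeta{\boldsymbol\beta}
\def\Supp{\operatorname{Supp}}\def\ord{\operatorname{ord}}
\def\slope{\operatorname{sl}}\def\Pic{\operatorname{Pic}}

\title[Semiampleness of the moduli part]{On the Semiampleness of the Moduli Part for Generalized K\"ahler Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that the canonical bundle formula for generalized lc K\"ahler pairs preserves semiampleness: if the nef part is pulled back from a K\"ahler class on a variety with rational singularities, then the moduli part is pulled back from a K\"ahler class. The fibration need not be projective. We also show that smooth semipositivity alone is not preserved.
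\end{abstract}
\maketitle
\tableofcontents

Let $f:X\to Y$ be a fibration of normal compact K\"ahler varieties, and let $(X,B+\bbeta)$ be a generalized lc pair with $[K_X+B+\bbeta_X]=f^*\gamma$. When $f$ is projective, Hacon and P\u aun \cite[Theorem 0.3]{HP24} write $\gamma=[K_Y+B_Y+\bbeta^Y_Y]$, where the moduli part $\bbeta^Y$ is b-nef. They expect $\bbeta^Y$ to have a smooth positive representative whenever $\bbeta$ has one \cite[Remark 2.4]{HP24}. In this article we settle that question by proving a transcendental b-semiampleness theorem.

As in \cite{HX26}, a $(1,1)$-class is \emph{semiample} if it equals $g^*\omega$, where $g$ is a holomorphic map to a compact variety $V$ and $\omega$ is a K\"ahler class. This is weaker than the usual notion, even for line bundles. We call the class \emph{strongly semiample} if we can also arrange the following.
\begin{enumerate}
\item[(A)] If $A\subset V$ is a compact analytic subset and $\omega$ is the class of an $\R$-line bundle on a resolution of $A$, then it is the class of an $\R$-line bundle on a neighborhood of $A$.
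\end{enumerate}
Condition (A) is automatic if $V$ has rational singularities (Lemma \ref{l-semi}). For the class of an $\R$-line bundle, strong semiampleness is ordinary semiampleness up to numerical equivalence. A b-class is called (strongly) semiample if it descends to such a class on some resolution.

\begin{theorem}\label{t-main}
Let $f:X\to Y$ be a morphism of normal compact K\"ahler varieties with $f_*\OO_X=\OO_Y$. Let $(X,B+\bbeta)$ be a generalized klt (resp. lc) pair with $[K_X+B+\bbeta_X]=f^*\gamma$. If $\bbeta$ is strongly semiample, then $\gamma=[K_Y+B_Y+\bbeta^Y_Y]$, where $(Y,B_Y+\bbeta^Y)$ is generalized klt (resp. lc) and $\bbeta^Y$ is strongly semiample.
\end{theorem}

\begin{corollary}\label{c-kahler}
If $\bbeta$ descends to a K\"ahler class on a resolution of $X$, then $\bbeta^Y$ descends to a K\"ahler class on a normal modification of $Y$.
\end{corollary}

Thus the expectation of \cite{HP24} is correct for positive definite forms. For semipositive forms it fails.

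\begin{theorem}\label{t-ex}
There are a fibration $f:X\to Y$ of projective manifolds and a smooth closed form $\beta\geq0$, with $K_X+\beta\equiv f^*\gamma$, for which the moduli part descends to $Y$ but has no smooth semipositive representative on any modification of $Y$.
\end{theorem}

For $\bbeta=0$, rational $B$ and projective $f$, Theorem \ref{t-main} is the b-semiampleness theorem of Bakker, Filipazzi, Mauri and Tsimerman \cite{BFMT25}, reproved in \cite{HLS26}. Its algebraic case is an essential input here. For $\bbeta=0$, rational $B$, log smooth $(X,B)$ and smooth $Y$, projectivity is removed in \cite{OAI26}. A semiample b-divisor can be absorbed into the boundary, an idea used by Filipazzi \cite{Fil20}; see \cite{Has26} for b-nefness over analytic bases. In these works the nef part is a divisor. A transcendental class has no sections, so the morphism that it should define has to be built in another way. We use the following criterion.

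\begin{theorem}\label{t-crit}
A real $(1,1)$-class $\alpha$ on a compact K\"ahler manifold $Z$ is semiample if and only if the following hold.
\begin{enumerate}
\item[(a)] On some resolution of each irreducible subvariety of $Z$, including $Z$, the class $\alpha$ is the pull-back of a big class by a surjective morphism to a compact K\"ahler manifold (possibly a point).
\item[(b)] Every point lies in a largest connected $\alpha$-trivial compact analytic subset.
\item[(c)] The Bott--Chern class of $\alpha$ vanishes on every compact, possibly non-reduced, subspace with $\alpha$-trivial support.
\end{enumerate}
\end{theorem}

This is related to Keel's theorem \cite{Kee99}, and to \cite[Theorem 1.4]{HLS26}, which concerns line bundles on algebraic spaces. The proof borrows from Koll\'ar's gluing theory \cite{Kol13} and from the argument for Bott's vanishing theorem. As in \cite{HX26}, it ends with Fujiki's contraction theorem.

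We now describe the proof of Theorem \ref{t-main}. Suppose first that $f$ is projective. Near the subvarieties that should be contracted, (A) turns the nef part into a combination of line bundles. From \cite{BFMT25} we obtain polynomials which turn sections of these bundles into sections of the moduli part. They can be evaluated on non-reduced subspaces, and this gives (b) and (c). Condition (a) comes from adjunction and positivity of direct images. The general case is then reduced to projective, torus and symplectic fibrations. Only this last reduction uses \cite{Ou25} and \cite{HX26}. We do not know whether ``strongly'' can be deleted from both the hypothesis and the conclusion of Theorem \ref{t-main}.

\section{Preliminaries}

A \emph{fibration} is a proper surjective morphism with connected fibers. Resolutions of compact spaces in Fujiki's class $\mathcal C$ are always chosen K\"ahler.

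\subsection{Semiample classes}
For a possibly non-reduced space $T$ we put $\PP_T=\OO_T/\sqrt{-1}\,\R$ and $H^{1,1}_{\rm BC}(T)=H^1(T,\PP_T)$. An $\R$-line bundle is an element of $\Pic(T)\otimes\R$. A compact analytic set is \emph{$\alpha$-trivial} (resp. \emph{divisorial} for $\alpha$) if, on a resolution of each component, $\alpha$ is zero (resp. the class of an $\R$-line bundle). Both conditions pass to subsets and can be tested after a surjective pull-back.

We use Grauert's comparison theorem in the following form \cite[Chapter VI]{BS76}.
\begin{enumerate}
\item[(G)] Let $\pi:T\to S$ be proper, $\mathcal F$ coherent and $I\subset\OO_S$ a coherent ideal. Locally on $S$, for given $c$ and $n\gg0$, the kernel of $R^q\pi_*\mathcal F\to R^q\pi_*(\mathcal F/I^n\mathcal F)$ lies in $I^cR^q\pi_*\mathcal F$. Moreover, the source and target of this map have the same image in $R^q\pi_*(\mathcal F/I^c\mathcal F)$.
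\end{enumerate}

\begin{lemma}\label{l-desc}
Let $\pi:T\to S$ be proper with $\pi_*\OO_T=\OO_S$. Then $\pi^*$ is injective on $H^{1,1}_{\rm BC}$. A class, or a line bundle, which is trivial on all infinitesimal neighborhoods of the fibers comes from $S$.
\end{lemma}
\begin{proof}
For every compact space $N$, pluriharmonic functions on $N_{\rm red}$ are locally constant. Hence
\begin{equation}\label{e-inj}
H^1(N,\sqrt{-1}\,\R)\to H^1(N,\OO_N)\quad\text{is injective.}
\end{equation}
It follows that $\pi_*\PP_T=\PP_S$. By the Leray sequence, it remains to prove triviality near each fiber $N$. The class vanishes in $H^2(N,\R)$, so it comes from a germ $a$ of $R^1\pi_*\OO_T$. On each thickening of $N$, the germ $a$ comes from some $b\in H^1(N,\sqrt{-1}\,\R)$. By \eqref{e-inj}, $b$ does not depend on the thickening. Then $a=b$ by (G) and Krull's theorem. For a line bundle, (G) lifts a nowhere vanishing section from $N$.
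\end{proof}

\begin{lemma}\label{l-kahler}
A Bott--Chern class on a compact variety $W$ in class $\mathcal C$ is K\"ahler if it is big on a resolution of every irreducible subvariety.
\end{lemma}
\begin{proof}
We follow \cite[Section 3]{DP04}. Fix a representative $\theta$. By Noetherian induction on closed subsets $T$, we find a smooth $\psi$ with $\theta+dd^c\psi>0$ near $T$. K\"ahler currents with analytic singularities give a nowhere dense analytic set $T'\supset T_{\rm sing}$ and a smooth strictly $\theta$-psh function $\varphi$ on $T\setminus T'$, tending to $-\infty$ along $T'$. Suppose that $\psi'$ works for $T'$. For $C\gg0$, the regularized maximum of $\varphi$ and $\psi'-C$ is smooth and strictly $\theta$-psh on $T$. It extends with the same property to a neighborhood, as in \cite[Theorem 4]{Dem90}.
\end{proof}

In particular, K\"ahler classes pull back to K\"ahler classes under finite maps. Property (A) also pulls back, so we may always take $g$ to be a fibration onto a normal variety.

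\begin{lemma}\label{l-semi}
\begin{enumerate}
\item Property {\rm(A)} holds if $V$ has rational singularities.
\item Let $\rho:Z_1\to Z$ be a surjective morphism of compact K\"ahler manifolds. If $\rho^*\alpha$ is (strongly) semiample, then so is $\alpha$.
\item A sum of two strongly semiample classes, one of which is the class of an $\R$-line bundle, is strongly semiample.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) For a resolution $\tilde V$ we have $H^2(V,\Q)\subset H^2(\tilde V,\Q)$ and $H^2(V,\OO)=H^2(\tilde V,\OO)$. In particular $H^2(V,\Q)$ is a pure Hodge structure. Let $\tilde A$ be a resolution of $A$, and let $H\subset H^2(V,\Q)$ be the inverse image of ${\rm NS}(\tilde A)_\Q$. Then $\omega\in H_\R$. The image of $H$ in $H^2(A,\Q)$ is pure of weight two, so it injects into $H^2(\tilde A,\Q)$. Hence $H^{2,0}$ and $H^{0,2}$ vanish on a neighborhood $O$ which retracts onto $A$. As $H^{1,1}$ vanishes in $H^2(V,\OO)$, all of $H$ vanishes in $H^2(O,\OO)$. Thus $\omega|_O$ differs from the class of an $\R$-line bundle by an element of $H^1(O,\OO)$. Such an element is itself the class of a line bundle.

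(2) Let $Z_2\to Z$ be the Galois closure, with group $G$, of the Stein factorization of $\rho$. The map $Z_1\to V$ induces a map $Z_2\to V$. Let $Z_2\to V_2$ be its Stein factorization. Its fibers are the largest connected $\alpha$-trivial subsets. So $G$ acts on $V_2$, and it fixes the K\"ahler class by Lemma \ref{l-desc}. By averaging, this class descends to $V_2/G$, where it is K\"ahler by Lemma \ref{l-kahler}. Its pull-back to $Z$ is $\alpha$. Property (A) descends by taking norms of line bundles.

(3) By (A), that summand comes from an ample $\R$-line bundle on a projective variety $V'$. Use the map to $V\times V'$.
\end{proof}

\subsection{Boundary and moduli parts}
We call an effective $\R$-divisor $E$ on a compact K\"ahler manifold \emph{rigid} if it equals the negative part of its divisorial Zariski decomposition \cite{Bou04}. Its class then contains only one positive current. Rigidity depends only on the support and passes to smaller supports. It is preserved by pulling back under a generically finite morphism and adding exceptional divisors. It holds for the exceptional divisors of a bimeromorphic morphism, and it holds for $E$ if it holds for a surjective pull-back of $E$. On a projective manifold it means $\kappa_\sigma(E)=0$.

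We write $B=B^+-B^-$, where $B^\pm\geq0$ have no common components.

\begin{defn}
A fibration $f:(X,B+\beta)\to Z$ of compact K\"ahler manifolds is \emph{admissible} if:
\begin{enumerate}
\item $B$ is an snc $\R$-divisor whose horizontal coefficients are at most $1$;
\item $\beta=g^*\omega$ is strongly semiample, where $g:X\to V$;
\item $K_{X/Z}+B+\beta=f^*\chi$ for a $(1,1)$-class $\chi$;
\item $B^-|_{X_z}$ is rigid for a non-meager set of $z\in Z$.
\end{enumerate}
\end{defn}

For projective $f$, condition (4) then holds for very general $z$, by semicontinuity. The discriminant is $B_Z=\sum(1-a_P)P$, where $a_P$ is the lc threshold of $f^*P$ over a general point of $P$. We put $M_Z=\chi-B_Z$. Adding a pull-back to $B$ does not change $M_Z$.

Given a surjective morphism $\rho:Z_1\to Z$, let $X_1$ be a log resolution of the main component of $X\times_ZZ_1$. Define $B_1$ by requiring $K_{X_1/Z_1}+B_1$ to be the pull-back of $K_{X/Z}+B$. This \emph{base change} is admissible. As $Z_1$ runs over the modifications of $Z$, the classes $M_{Z_1}$ form the moduli part $\mathbf M$, which agrees with that of \cite{HP24}. We recall four standard facts.
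\begin{enumerate}
\item[(B1)] We have $B_{Z_1}=\rho^*B_Z$ along every prime divisor whose image has codimension at most one. This is the finite base change formula \cite{Amb04}, together with smooth base change.
\item[(B2)] If $\mathbf M$ descends to $Z$, then $(X,B+f^*\Delta)$ is sub-lc exactly over the locus where $(Z,B_Z+\Delta)$ is. Indeed, by flattening, every vertical divisor over $X$ dominates a divisor over $Z$.
\item[(B3)] For projective $f$, a vertical $\R$-divisor which is numerically trivial over $Z$ is a pull-back (see \cite[Lemma 3.3]{Bir12}).
\item[(B4)] Let $(F,D)$ be a projective snc sub-lc $\Q$-pair with $K_F+D\equiv0$ and $D^-$ rigid. Then it is crepant birational to a pair with effective boundary, and $K_F+D\sim_\Q0$. This is \cite{Gon11} applied to $(F,D^+)$.
\end{enumerate}

\begin{lemma}\label{l-bc}
If the moduli part of a base change is strongly semiample, then so is $\mathbf M$.
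\end{lemma}
\begin{proof}
Suppose that the moduli part of the base change descends to $Z_1$. By flattening, for every sufficiently high smooth model $Z'$ of $Z$ there is a normal modification $Z_1'$ of $Z_1$ which is equidimensional over $Z'$. On a resolution of $Z_1'$, (B1) shows that the pull-backs of $M_{Z'}$ and $M_{Z_1}$ differ by a divisor exceptional over $Z_1'$. It is zero by the negativity lemma. Hence $\mathbf M$ descends to $Z'$, and Lemma \ref{l-semi}(2) applies.
\end{proof}

Our main theorem will be proved in the following form.

\begin{theorem}\label{t-adm}
The moduli part of an admissible fibration is strongly semiample.
\end{theorem}

\section{A criterion for semiampleness}

In this section we prove Theorem \ref{t-crit}. The three conditions are clearly necessary, so we assume that they hold. They pass to every compact K\"ahler manifold mapping to $Z$. By induction, $\alpha$ is semiample on every such manifold of smaller dimension. By Lemma \ref{l-semi}(2) we may modify $Z$ freely.

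A \emph{leaf} of a subspace $T$ is a largest connected $\alpha$-trivial compact analytic subset of $T$. We call $T$ \emph{contractible} if there is a morphism $\pi:T\to S$ of compact complex spaces, with $\pi_*\OO_T=\OO_S$, whose fibers are the leaves. We begin with two observations.

\smallskip\noindent
(C1) \emph{If the space of leaves is Hausdorff, and each leaf $N$ is the zero set of a holomorphic map $u$ from a neighborhood of $N$ in $T$ to some $\C^m$, then $T$ is contractible.}

Indeed, by (c) the class $\alpha$ is topologically trivial near $N$. So all compact analytic sets near $N$ are $\alpha$-trivial. After shrinking, $u$ is proper onto an open set. Near $N$, the connected components of its fibers are exactly the leaves. The Stein factorizations therefore glue.

\smallskip\noindent
(C2) \emph{Let $\mu:Z\to Z_0$ be a fibration onto a manifold from which $\alpha$ is pulled back, and let $A\subset Z_0$ be analytic. If all thickenings of $\mu^{-1}A$ are contractible, then so are all thickenings of $A$.}

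Indeed, the two spaces of leaves coincide. By (G), a function on a sufficiently high thickening of $\mu^{-1}A$ induces a function on a given thickening of $A$. Now apply (C1).

\begin{claim}\label{c-thick}
All thickenings of a proper analytic subset $A\subset Z$ are contractible.
\end{claim}
\begin{proof}
Let $d$ be the largest integer such that $\alpha^d\neq0$ on a resolution of some component of $A$, with $d=-1$ if $A$ is empty. We use induction on $d$, for all modifications of $Z$ at once. By (C2) we may assume that $A=D=\bigcup D_i$ is an snc divisor.

\smallskip\noindent\emph{Step 1: $D$ is contractible.}
Let $\pi_i:D_i\to S_i$ be the contractions, and put $S=\bigsqcup S_i$. This is a normal space of dimension $d$. The images of the $D_i\cap D_j$ in $S\times S$ are finite over both factors. They generate an equivalence relation $R$, whose classes correspond to the leaves of $D$. By (b) these classes are finite.

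Let $R'$ be the relation generated by the $d$-dimensional components of these images, on the $d$-dimensional part of $S$. A finite surjection from an irreducible space onto a normal one is universally open. So $R'$ is a union of irreducible $d$-dimensional sets. There are finitely many of them, since the class of a very general point is finite.

Let $\Sigma$ be the union of the smaller components of $S$ with the $R'$-saturation of the projections of the remaining generators. Then $\dim\Sigma<d$, the set $\Sigma$ is $R$-saturated, and $R=R'$ outside $\Sigma$. The induction hypothesis applies to the inverse image $A'\subset D$ of $\Sigma$. In particular $R|_\Sigma$ is closed. So $R$ is closed, and $S/R$ is Hausdorff.

Fix a class $F\subset S$. Consider the functions $u$ near $F$ for which $u|_\Sigma$ is $R$-invariant. They include all functions vanishing on $\Sigma$. By (G), they also include lifts of the functions induced on $\Sigma$ by a high thickening of $A'$. Hence finitely many of them cut out $F$.

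Let $\bar u$ be the average of $u$ over general $R'$-classes, and put $\bar u=u$ on the smaller components. By normality $\bar u$ extends holomorphically. It equals $u$ on $\Sigma$, so it is $R$-invariant. By Newton's identities, the common zeros of finitely many averages $\overline{u^k}$ are zeros of $u$. Since $D$ is snc, invariant functions glue to holomorphic functions on $D$. We conclude by (C1).

\smallskip\noindent\emph{Step 2: the obstruction to thickening vanishes generically.}
Suppose that $\pi:mD\to S_m$ is a contraction, and now write $S=(S_m)_{\rm red}$. Put $J=\OO_D(-mD)$ and $\mathcal G=R^1\pi_*J$. The obstruction to lifting a function to $(m+1)D$ is a derivation $\delta:\OO_{S_m}\to\mathcal G$. The nilradical $\mathfrak n$ of $\OO_{S_m}$ kills $\mathcal G$, so $\delta|_{\mathfrak n}$ is linear. Thus $\bar{\mathcal G}=\mathcal G/\delta(\mathfrak n)$ is coherent on $S$, and $\delta$ induces a linear map
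\[\Omega^1_S\to\bar{\mathcal G}.\]
Let $\mathcal K$ be its kernel and $\mathcal G'$ its image. A germ $u\in\OO_S$ lifts to $(m+1)D$ if and only if $du\in\mathcal K$. We will show that $\dim\Supp\mathcal G'<d$.

View $\alpha$ as a $\PP$-torsor. By (c) and Lemma \ref{l-desc}, its restriction to $mD$ has sections $e_i$ over the members of an open cover of $S_m$. Their differences $e_j-e_i$ are given by functions $h_{ij}$ on $S_m$. The obstruction to lifting $e_i$ is a section $a_i$ of $\mathcal G$, and $a_j-a_i=\delta h_{ij}$.

Fix $s\in S$ and $c>0$. By (c), the torsor has a section $e'$ on an arbitrarily high thickening of $\pi^{-1}(s)$ in $(m+1)D$. By \eqref{e-inj}, the difference $e_i-e'$ is given by a function on the corresponding thickening in $mD$. By (G), on a lower but still arbitrarily high thickening, this function comes from some $u\in\OO_{S_m,s}$. So $e_i-u$ lifts along that thickening. The Artin--Rees lemma and (G) give
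\begin{equation}\label{e-AR}
a_i-\delta u\in\mathfrak m_s^c\,\mathcal G_s.
\end{equation}
As $c$ is arbitrary, the image of $a_i$ in $\bar{\mathcal G}$ lies in $\mathcal G'$. After refining the cover, it is the image of a $1$-form $\eta_i$. Then $dh_{ij}-\eta_j+\eta_i$ is a cocycle with values in $\mathcal K$.

Let $\tilde S$ be a resolution of a $d$-dimensional component of $S$. Up to a non-zero constant, this cocycle represents the descended class of $\alpha$ in $H^1(\tilde S,\Omega^1)$. Its $d$-th power is non-zero, because the component is finitely covered by some $S_i$, on which the class is K\"ahler. So $\mathcal K$ has rank $d$ there, and $\mathcal G'$ vanishes generically.

\smallskip\noindent\emph{Step 3: $(m+1)D$ is contractible.}
Let $I$ be the ideal of $\Sigma=\Supp\mathcal G'$. Outside $\Sigma$, all functions on $S$ lift. Fix $s\in\Sigma$, and choose $c$ with $I^c\mathcal G'=0$ and $I^c\bar{\mathcal G}\cap\mathcal G'=0$ near $s$. The elements of $I^{c+1}$ lift.

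By induction, $\pi^{-1}(s)$ is cut out by functions on an arbitrarily high thickening of $\pi^{-1}\Sigma$ in $(m+1)D$. As in the proof of \eqref{e-AR}, we approximate them along $\Sigma$ by germs $u\in\OO_{S_m,s}$ with $\delta u\in I^c\mathcal G$. These germs on $S$ lift as well. Together with $I^{c+1}$ they cut out $s$, and (C1) applies.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t-crit}]
By (a), after modifications there is a fibration $Z\to S$ of compact K\"ahler manifolds such that $\alpha$ is the pull-back of $\kappa+E$. Here $\kappa$ is K\"ahler and $E\geq0$ is a $\Q$-divisor, which we make integral by rescaling $\alpha$. All positive-dimensional leaves of $S$ lie in $E$.

By Claim \ref{c-thick} and (C2), each $nE$ has a contraction $\pi$. On its fibers $-E\equiv\kappa$, so $-E$ is $\pi$-ample by the Nakai--Moishezon criterion. Filtering by the sheaves $\OO_E(-jE)$ with $j\geq n$, we get
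\[R^1\pi_*\OO_{nE}(-lnE)=0\qquad\text{for } n\gg0\text{ and all }l>0.\]
Relative ampleness and this vanishing are the hypotheses of \cite[Theorem 2]{Fjk75}. That theorem extends $\pi$ to a modification $S\to W$ which is an isomorphism outside $E$. We may take $W$ normal.

The fibers of $Z\to W$ are the leaves, so $\alpha$ descends to $W$ by Lemma \ref{l-desc}. The descended class is big on $W$. A proper subvariety of $W$ is finitely covered by the contraction of a manifold of dimension less than $\dim Z$, so the class is big on it too. By Lemma \ref{l-kahler} it is K\"ahler.
\end{proof}

\section{Fiber integrals and sections of the moduli part}

In this section $f$ is projective and admissible, and the horizontal coefficients of $B$ are less than $1$. We use $\chi$ and $\beta=g^*\omega\geq0$ also for smooth representatives. Let $Z^\circ$ be a Zariski open set over which $(X,B)$ is relatively snc. A metric on $K_{X/Z}+B$ with curvature $f^*\chi-\beta$ defines finite measures $\mu_z$ on the fibers, with the singularities of $|s_B|^{-2}$. Put
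\[\Phi(z)=-\log\int_{X_z}\mu_z,\qquad z\in Z^\circ.\]
For an arc $a:(\C,0)\to Z$, the \emph{slope} of $\Phi$ is $\slope_a\Phi=\lim\Phi(a(t))/\log|t|^2$. By \emph{general arcs} we mean all arcs not contained in some nowhere dense analytic set. They pass through every point. We need two facts.
\begin{enumerate}
\item[(I1)] Near a general point of a divisor $\{t=0\}$ with discriminant coefficient $b$, we have $e^{-\Phi}\asymp|t|^{-2b}\,|\log|t||^e$ for some $e\geq0$. This is a computation in monomial coordinates (see \cite{BJ17}). It applies after any base change, in particular over an arc.
\item[(I2)] We have $\chi+dd^c\Phi\geq0$ on $Z^\circ$. More generally, let $\psi$ be quasi-psh with $\beta+dd^c\psi\geq f^*\eta$, where $\eta$ is smooth and closed, and let $e^{-\psi}\mu_z$ have finite mass for general $z$. Then $-\log\int e^{-\psi}\mu_z$ is $(\chi-\eta)$-psh on a Zariski open set.
\end{enumerate}
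Fact (I2) is the positivity of the $L^2$ metric on adjoint direct images \cite{PT18}. It is applied to $f_*\OO_X(\lceil-B\rceil)$, which has rank one by rigidity.

We first restate the theorem of \cite{BFMT25} in these terms, allowing real coefficients.

\begin{proposition}\label{p-alg}
Let $\mathcal X\to\mathcal H$ be a smooth projective fibration of algebraic varieties, and let $\mathcal D(d)=\sum d_i\mathcal D_i$ be a relatively snc $\R$-divisor with $d_i<1$. Assume that $K+\mathcal D(d)\equiv0$ on the fibers, and that $\mathcal D(d)^-$ is rigid on very general fibers. After shrinking $\mathcal H$, there are:
\begin{itemize}
\item a convex combination $d=\sum c_jd^j$ of rational vectors with the same signs as $d$, where $c_j>0$;
\item an integer $r>0$ such that each $r(K_{\mathcal X/\mathcal H}+\mathcal D(d^j))$ is trivial on the fibers;
\item finite tuples $\sigma_j$ of algebraic sections of these bundles,
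\end{itemize}
with the following property. Put $\nu_j=|\sigma_j|^{2/r}$ and $\nu=\prod\nu_j^{c_j}$, viewed as measures on the fibers. Along every meromorphic map from a punctured disc to $\mathcal H$, the logarithms of their masses are $o(\log|t|)$.
\end{proposition}
\begin{proof}
By \cite{ALT18}, over a smooth projective alteration $\mathcal Z$ of a compactification of $\mathcal H$, the family has a semistable model $p:\mathcal X'\to\mathcal Z$. Locally it is given by $t_l=\prod_{i\in J_l}x_i$ with disjoint sets $J_l$, and the horizontal boundary is given by other coordinates.

Let $\mathcal D'(d)$ be the horizontal crepant transform. Applying (B4) to rational approximations of $d$, we find a vertical divisor $\mathcal V$ with $K_{\mathcal X'/\mathcal Z}+\mathcal D'(d)+\mathcal V\equiv_{\mathcal Z}0$. After subtracting a pull-back, $\mathcal V\leq0$, and $\mathcal V$ has a zero coefficient over each boundary divisor of $\mathcal Z$. Write $(d,\mathcal V)=\sum c_j(d^j,\mathcal V^j)$, using nearby rational points of the smallest rational affine space that contains $(d,\mathcal V)$. They satisfy the same conditions. By (B3) and (B4),
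\[K_{\mathcal X'/\mathcal Z}+\mathcal D'(d^j)+\mathcal V^j\sim_\Q p^*M_j,\]
and the discriminant is zero.

Let $v$ be the mass of $\nu$ or of $\nu_j$, formed with local generators of the bundles $rM_j$. The local equations give $v\leq C\prod|\log|t_l||^{e}$. By (I2), $-\log v$ is psh off the boundary. By (I1), it is bounded above near general boundary points. So it extends across codimension two, and is locally bounded above everywhere. Thus $\log v=o(\log|t|)$ along arcs. In particular, the $j$-th moduli part descends to $\mathcal Z$.

By \cite[Theorem 1.5]{BFMT25}, the moduli part of an algebraic lc-trivial fibration with generically effective boundary is b-semiample. By (B4), this applies to $\mathcal D(d^j)$ over a compactification of $\mathcal H$. Let $\sigma_j$ be a tuple of generating sections. By (B1) their pull-backs generate $rM_j$. Finally, every arc lifts to $\mathcal Z$ after a finite cover.
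\end{proof}

We return to $f$. After modifying $Z$, the image $\mathcal Y\subset Z\times V$ of $X$ is flat over $Z$. The support of $\mathcal Y_z$ is $g(X_z)$.

Let $T\subset Z$ be compact, connected and divisorial for $\chi$. Then $g(f^{-1}T)$ is divisorial for $\omega$. By (A), near this set $\omega=\sum a_iL_i$ with line bundles $L_i$. Taking a small rational simplex around $\omega$, we may assume that the $L_i$ are positive and that $a_i>0$. Fix a small connected neighborhood $U$ of $T$. For $k\gg0$ the spaces
\[\E_z=\bigoplus_iH^0(\mathcal Y_z,L_i^k)\]
form a vector bundle $\E\to U$, compatible with base change, and they generate the $L_i^k$. For a local section $s=(s_i)$ of $\E$, we put $H_s=\sum(a_i/k)\operatorname{div}(s_i)$ on $X$.

\begin{proposition}\label{p-tau}
After modifying $Z$ and subtracting a pull-back from $B$, the following hold.
\begin{enumerate}
\item $\Phi$ has slope zero along general arcs. In particular $B_Z=0$, $\mathbf M$ descends to $M=\chi$, $\Phi$ is bounded above, and $(X,B+f^*\Sigma)$ is sub-lc for every local reduced snc divisor $\Sigma$.
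\item For all $T$, $U$ and $k$ as above, there are line bundles $N_j$ on $U$ and numbers $e_j>0$ with
\begin{equation}\label{e-pic}
K_{X/Z}+B+\sum a_ig^*L_i=f^*\sum e_jN_j\quad\text{in }\Pic(X_U)\otimes\R.
\end{equation}
There are also holomorphic maps $\tau_j:\E\to N_j^{\oplus m}$ over $U$. On each fiber, $\tau_j$ is a non-zero polynomial map, homogeneous of positive degree in each $s_i$.
\item Let $\Sigma$ be the union of the coordinate hyperplanes at $z\in U$. Let $s$ be a local section of $\E$, not contained in a certain nowhere dense analytic subset of $\E$. If $(X,B+H_s+f^*\Sigma)$ is sub-lc near $X_z$, then $\tau_j(s(z))\neq0$ for all $j$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: the polynomials.}
Fix an $f$-very ample line bundle. For general $(z,s)\in\E$, a basis of its sections on $X_z$ embeds $X_z$, the components of $B|_{X_z}$ and the $\operatorname{div}(s_i)$ in projective space. This gives a point in a product of Hilbert schemes. Let $\mathcal H$ be the Zariski closure of all these points, which is irreducible. We apply Proposition \ref{p-alg} over an open subset of $\mathcal H$, with the coefficients of $B+H_s$. Write the $j$-th rational boundary as $B_j+\sum_ih_{ij}\operatorname{div}(s_i)$, where $B_j$ is horizontal and $h_{ij}>0$.

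The resulting forms $\sigma_j$ on $X_z$ do not depend on the basis. Indeed, on an orbit of the general linear group they are rational functions times a fixed form. By the estimate for $\nu_j$, these functions have no poles on a smooth compactification of the group, so they are constant. Using local meromorphic bases, we see that $\sigma_j$ is meromorphic on $\E$.

The line bundle $\Lambda_j=r(K_{X/Z}+B_j+k\sum_ih_{ij}g^*L_i)$ is trivial on general fibers. So $\Lambda_j=f^*N_j+E_j$, where $N_j=(f_*\Lambda_j)^{\vee\vee}$ and $E_j$ is vertical. We set
\[\tau_j(z,s)=\sigma_j(z,s)\prod_is_i^{rh_{ij}}\in N_{j,z}^{\oplus m}.\]
It is homogeneous of degree $rh_{ij}$ in $s_i$. For fixed general $z$ and bounded $s$, the mass of $\nu_j$ is at least a positive constant times $|\tau_j|^{2/r}$. So $\tau_j$ has no poles on $\E_z$. Hence it is a polynomial in $s$ with meromorphic coefficients. These coefficients generate a subsheaf $\mathfrak a_jN_j$, where $\mathfrak a_j$ is a coherent fractional ideal.

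\smallskip\noindent\emph{Step 2: slopes.}
Put $e_j=c_j/r$, and let $B^v$ be the vertical part of $B$. The divisor $B^v+\sum e_jE_j$ is numerically trivial over $U$. By (B3) it equals $f^*E_0$ for some $E_0$. Therefore
\[K_{X/Z}+B+\sum a_ig^*L_i=f^*\Big(\sum e_jN_j+E_0\Big).\]
Up to a smooth positive factor on $X_U$, we have
\[\nu=|s_{E_0}|^2\prod_j|\tau_j|^{2e_j}\prod_i|s_i|^{-2a_i/k}\,\mu_z.\]
Put $\Phi_s=-\log\int\prod|s_i|^{-2a_i/k}\mu_z$. For a general arc $(a,s)$ in $\E$, Proposition \ref{p-alg} gives
\begin{equation}\label{e-slope}
\slope_a\Phi_s=\ord_aE_0+\sum e_j\ord_a\tau_j(s).
\end{equation}
Fix a general arc $a$, and let $s$ be a general constant section in a trivialization of $a^*\E$. Then $\ord_a\tau_j(s)=\ord_a\mathfrak a_j$. Also $\slope_a\Phi_s=\slope_a\Phi$, by (I1) and Bertini's theorem on a log resolution of the family over $a$. Thus
\begin{equation}\label{e-slope2}
\slope_a\Phi=\ord_aE_0+\sum e_j\ord_a\mathfrak a_j.
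\end{equation}

\smallskip\noindent\emph{Step 3: the model.}
Points are divisorial, so finitely many sets $U$ cover $Z$. Over each of them take the normalized blow-up of $\prod\mathfrak a_j$. By \eqref{e-slope2}, the slopes of $\Phi$ on it are the orders of an $\R$-Cartier divisor whose negative is relatively ample. This property determines the blow-up, so these spaces glue. Replace $Z$ by a resolution of the result, and $B$ by $B-f^*B_Z$. Then the slopes vanish. The rest of (1) follows from (I1), (I2) and (B2), which we apply over open subsets of $Z$.

Now run Steps 1 and 2 on this model, for any $T$ and $k$. The right side of \eqref{e-slope2} vanishes along general arcs through every point. As $e_j>0$, this forces $\mathfrak a_j=\OO(-D_j)$ for divisors $D_j$ with $E_0+\sum e_jD_j=0$. Replacing $N_j$ by $N_j(-D_j)$ gives (2).

In (3), the discriminant of $B+H_s$ along the exceptional divisor of the blow-up of $z$ is at most zero. So $\slope_a\Phi_s\leq0$ along a general line through $z$. By \eqref{e-slope}, all $\tau_j(s)$ have order zero along this line.
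\end{proof}

\section{Adjunction for the moduli part}

In this section $f$ is projective and admissible. We compare its moduli part with that of an lc center, following the approach of \cite{FG14}.

\begin{lemma}\label{l-local}
Over a neighborhood of $z\in Z$, let $D$ be the crepant transform of some $B+f^*\Delta$ on a log resolution. Assume that $D$ is sub-lc with effective discriminant. Let $S$ be a component of $D^{=1}$ which meets the fiber over $z$, and put $D_S=(D-S)|_S$.
\begin{enumerate}
\item Let $C\ni z$ be a smooth divisor with discriminant coefficient $1$, such that $D\cup f^{-1}C$ is snc and $f(S)\not\subset C$. Then $S$ meets, over $z$, a component of $D^{=1}$ which maps into $C$.
\item If $f(S)$ has codimension at most one, then $D_S^-$ is rigid on very general fibers of $S\to f(S)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Near $g(X_z)$ write $\omega=\sum a_iL_i$ as above. Add to $D$ general members of $|g^*L_i^k|$ with coefficients $a_i/k$. Then approximate by a $\Q$-divisor, preserving all rational affine relations among the coefficients. This changes neither $D^{=1}$ nor $A=\lceil D^-\rceil$. By (B3) and (B4) we may thus assume that $K_X+D\sim_\Q0$ near $X_z$.

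(1) By rigidity, the sections of $A$ are pull-backs of meromorphic functions. A pole along $P$ would give $f^*P\leq A$ over a general point of $P$, and so a negative discriminant. Hence $f_*\OO_X(A)=\OO_Z$.

Let $G$ be the sum of the components of $D^{=1}$ mapping into $C$. Its image contains $z$. We have $A-S-G\sim_\Q K_X+\Theta$, where $\Theta=D+A-S-G$ is an snc boundary with no lc center over $C$. By \cite[Theorem 1.1]{Fuj22b}, the associated subvarieties of $R^1f_*\OO_X(A-S-G)$ are images of strata of $(X,\Theta)$. So this sheaf has no sections supported in $C$.

If $S$ and $G$ were disjoint over $z$, the function equal to $1$ on $G$ and to $0$ on $S$ would therefore lift to $f_*\OO_X(A)=\OO_Z$. The lift would take both values at $z$, which is absurd.

(2) Restrict to a very general point if $S$ is horizontal, and otherwise to a very general disc transversal to $f(S)$. Run the minimal model program with scaling for $K_X+D^+\sim_\Q D^-$ \cite{Fuj22a}. After finitely many steps the transform of $D^-$ is a limit of movable divisors. Its horizontal part then vanishes by rigidity. What is left does not contain the central fiber, so it vanishes by \cite[Lemma 3.3]{Bir12}.

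The program is an isomorphism outside $D^-$. So $(S,D_S)$ is crepant birational to a pair with effective boundary on a normal variety $S_0$. Since $(S,D_S)$ is snc and sub-lc, every divisor centered in $D_S^-$ has log discrepancy greater than $1$. On a common resolution, the pull-back of $D_S^-$ is thus exceptional over $S_0$, and hence rigid.
\end{proof}

\begin{proposition}\label{p-adj}
\begin{enumerate}
\item Let $S$ be a horizontal component of $B^{=1}$ with connected fibers over $Z$. Then $(S,B_S+\beta|_S)\to Z$ is admissible, with moduli part $\mathbf M$.
\item Suppose that $f$ is as in Proposition \ref{p-tau}(1), and let $Q\subset Z$ be a smooth prime divisor. Then there is a projective admissible fibration $S\to\tilde Q$, with $\dim S<\dim X$ and $\tilde Q\to Q$ generically finite, whose moduli part descends to $M|_{\tilde Q}$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Admissibility is Lemma \ref{l-local}(2). Let $P$ be a prime divisor on a smooth model of $Z$. Apply Lemma \ref{l-local}(1) to $B+a_Pf^*P$ at a general point of $P$. It shows that the threshold on $S$ is also $a_P$.

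(2) Let $D$ be the transform of $B+f^*Q$ on a log resolution, and let $S\subset D^{=1}$ be a component dominating $Q$. Then
\[K_S+D_S+\beta|_S=f^*(K_Q+M|_Q).\]
Let $S\to Q_1\to Q$ be the Stein factorization. After resolving, $S\to Q_1$ is admissible by Lemma \ref{l-local}(2).

Let $P\subset Q$ be a prime divisor. Near a general point of $P$, write $P=Q\cap C$ transversally. The pair $(X,B+f^*(Q+C))$ is sub-lc. By adjunction and Lemma \ref{l-local}(1), the threshold of $f^*P$ on $(S,D_S)$ equals $1$ over every divisor of $Q_1$ above $P$. This says that $K_{Q_1}+B_{Q_1}$ is the pull-back of $K_Q$. So the moduli class on $Q_1$ is the pull-back of $M$.

The hypothesis persists after blowing up $Z$ along smooth centers in $Q$. By flattening, every divisor over $Q_1$ lies over a divisor on such a blow-up of $Q$. So the same equality holds on all models of $Q_1$.
\end{proof}

\section{Proof of Theorem \ref{t-adm} for projective morphisms}

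We use induction on $\dim X$. If $B^{=1}$ has a horizontal component, then after a base change it has one with connected fibers. We conclude by Proposition \ref{p-adj}(1) and Lemma \ref{l-bc}. Otherwise we take the model of Proposition \ref{p-tau} and verify the conditions of Theorem \ref{t-crit} for $M$.

\smallskip\noindent\emph{Step 1: condition {\rm(c)}.}
Let $T$ and $U$ be as in Proposition \ref{p-tau}, and let $T'\subset U$ be any compact subspace. Let $V'\subset V$ be the scheme-theoretic image of $\mathcal Y_{T'}$. The $L_i$ are ample on $V'$. For $k\gg0$, Serre vanishing for $T'\times V'\to T'$ shows that $\bigoplus H^0(V',L_i^k)$ generates $\E|_{T'}$. Evaluating the $\tau_j$ on these sections, we see that
\begin{equation}\label{e-gg}
\text{for $k\gg0$, each $N_j|_{T'}$ is globally generated.}
\end{equation}
If the support of $T'$ is $M$-trivial, the maps defined by the $N_j|_{T'}$ have finite image, so these bundles are trivial. As $M$-trivial sets are divisorial, \eqref{e-pic} gives (c).

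\smallskip\noindent\emph{Step 2: condition {\rm(b)}.}
Fix $z$, and let $\Sigma$ be the union of the coordinate hyperplanes at $z$. Choose finitely many points $x_l\in X_z$ such that each lc center of $(X,B+f^*\Sigma)$ near $X_z$ contains one of them. Put
\[p_l=g(x_l),\qquad T_z=\bigcup_l f(g^{-1}(p_l)).\]
On $g^{-1}(p_l)$ we have $f^*M=K_{X/Z}+B$. So $T_z$ is divisorial.

We claim that every connected $M$-trivial set $N\ni z$ lies in $T_z$. Suppose that $z'\in N\setminus T_z$, and use Step 1 with $T=T'=N$. For some large $k_0$, a section $s_0\in H^0(V',L_1^{k_0})$ vanishes on $\mathcal Y_{z'}$ and at no $p_l$. Extend $s_0|_{\mathcal Y_z}$ to a section $\tilde s_0$ on $\mathcal Y$ over a neighborhood of $z$. Its divisor on $X$ contains no lc center. So for $k\gg0$ the pair
\[\big(X,\ B+f^*\Sigma+(a_1/k)\operatorname{div}\tilde s_0\big)\]
is sub-lc near $X_z$.

Let $s_1$ be a general linear combination of the products $\tilde s_0u$ and $tu'$. Here $u$ and $u'$ run over local generators of the direct images of $L_1^{k-k_0}$ and $L_1^k$, and $t$ runs over the coordinates at $z$. Let the other $s_i$ be general. By Bertini's theorem, Proposition \ref{p-tau}(3) applies. Thus $\tau_j(s(z))\neq0$.

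By construction, $s(z)$ is the restriction of a tuple $s'$ of sections on $V'$ whose first entry is divisible by $s_0$. Since $N_j|_N$ is trivial, $\tau_j(s')$ is constant on $N$. But it vanishes at $z'$, by homogeneity. This contradiction proves the claim.

Apply \eqref{e-gg} to the connected component of $T_z$ through $z$. The $N_j$ map it to a product of projective spaces. The connected component through $z$ of a fiber of this map is the required largest set.

\smallskip\noindent\emph{Step 3: condition {\rm(a)}.}
A proper subvariety of $Z$ is dominated by a smooth divisor on a modification of $Z$. By Proposition \ref{p-adj}(2), induction and Lemma \ref{l-semi}(2), $M$ is semiample on its resolutions. It remains to treat $Z$ itself.

Let $\bar Z$ be a resolution of the image of $z\mapsto\mathcal Y_z$ in the Douady space of $V$, and let $\kappa$ be a K\"ahler form on $\bar Z$. We may assume that $\rho:Z\to\bar Z$ is a morphism. The fibers of $\rho$ are divisorial, because each $g(X_z)$ is divisorial for $\omega$.

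Over a small ball in $\bar Z$ the bundle $\E$ is trivial, so the $N_j$ are globally generated there. The Stein factorizations of the resulting maps over $\bar Z$ contract exactly the $M$-trivial subvarieties of the fibers of $\rho$. So they glue to $Z\to S\to\bar Z$. The class $M$ descends to a class $M_S$, which is locally over $\bar Z$ that of a relatively ample $\R$-line bundle. Hence $M_S+C\kappa$ is K\"ahler for $C\gg0$. To prove that $M_S$ is big, it suffices to show that $M-\epsilon\rho^*\kappa$ is pseudo-effective for some $\epsilon>0$.

A general $\mathcal Y_z$ is irreducible and reduced, so it is determined in the family by sufficiently many of its points. For $n\gg0$, the main component of the $n$-fold fiber power of this family over $\bar Z$ is therefore generically finite over its image in $V^n$. The sum of the $n$ pull-backs of $\omega$ is big on it. So on a resolution of the main component of $X\times_Z\dots\times_ZX$, there is a quasi-psh function $\psi\leq0$ with analytic singularities such that
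\[\sum_{i=1}^n{\rm pr}_i^*\beta+dd^c\psi\geq\epsilon\kappa.\]
Scaling down $\psi$ and $\epsilon$, we may assume that $\Psi=-\log\int e^{-\psi}\mu_z^{\otimes n}$ is finite for general $z$. The direct image in (I2) still has rank one. Hence $n\chi-\epsilon\rho^*\kappa+dd^c\Psi\geq0$ on a Zariski open set. Since $\Psi\leq n\Phi$ is bounded above, this current extends to $Z$, as required.

\smallskip\noindent\emph{Step 4: property {\rm(A)}.}
By Theorem \ref{t-crit}, $M=h^*\omega_W$ for a fibration $h:Z\to W$ and a K\"ahler class $\omega_W$. Let $A\subset W$ be connected and divisorial, and take $T=h^{-1}A$. By \eqref{e-pic}, the $\R$-line bundle $\sum e_jN_j$ on $U$ does not depend on $k$. Write it as $\sum e_l'P_l$, with line bundles $P_l$ and $\Q$-linearly independent numbers $e'_l$.

By Step 1, each $P_l$ is torsion on every thickening $N'$ of a fiber $N$ of $h$ over $A$. The kernel of $\Pic N'\to\Pic N_{\rm red}$ is a complex vector space. So one power of $P_l$ is trivial on all these thickenings. By the proof of Lemma \ref{l-desc} and compactness, a power of $P_l$ descends to a neighborhood of $A$. This proves (A).\qed

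\section{Proof of Theorem \ref{t-main}}

We now remove the projectivity assumption by factoring $f$.

\begin{lemma}\label{l-tower}
Let $X\xrightarrow{q}R\to Z$ be fibrations such that $X\to Z$ and $q$ are admissible. Suppose that the moduli part of $q$ descends to a strongly semiample class $M_R$, and that $B_R$ is snc. Then $(R,B_R+M_R)\to Z$ is admissible, with moduli part $\mathbf M$.
\end{lemma}
\begin{proof}
Everything except rigidity follows from (B2). Let $P$ be a horizontal component of $B_R$ with coefficient $b<0$. By (B2), $(X,B+(1-b)q^*P)$ is sub-lc over a general point of $Z$. So there $q^{-1}P\subset\Supp B^-$. Hence $B_R^-$ is rigid on a non-meager set of fibers.
\end{proof}

We will use the theorem of \cite{CH24} that a fibration of compact K\"ahler manifolds is projective if all holomorphic $2$-forms come from the base. This holds when the general fiber has $h^{1,0}=h^{2,0}=0$.

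\begin{proof}[Proof of Theorem \ref{t-adm}]
We use induction on the relative dimension. Below, $F=X_z$ is a very general fiber among those on which $B^-$ is rigid.

\smallskip\noindent\emph{Step 1: uniruled fibers.}
After modifications, let $q:X\to R$ be the relative rational quotient \cite{Cam04}. It is projective by \cite{CH24}. The manifold $R_z$ is not uniruled, so $K_{R_z}$ is pseudo-effective by \cite{Ou25}. By Lemma \ref{l-tower} and the projective case, it suffices to show that $B^-$ is rigid on a very general fiber $G$ of $F\to R_z$.

Choose a $q$-ample line bundle $A$ on $F$ and a class $\kappa$ on $R_z$ such that $A+q^*\kappa$ is K\"ahler. Given $\epsilon>0$, take close rational approximations $D$ of $B^+$ and $E$ of $B^-$, with $(F,D)$ klt. Then
\[K_{F/R_z}+D+\alpha=E+\epsilon A+q^*(\epsilon\kappa-K_{R_z})\]
with $\alpha$ K\"ahler. By \cite[Theorem 6.2]{HP24}, this class contains a positive current whose restriction to $G$ is given by the sections of $m(E+\epsilon A)|_G$, for any sufficiently divisible $m$. Add the pull-back of a positive current in $K_{R_z}$. We get positive currents whose classes tend to that of $B^-$ as $\epsilon\to0$.

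Let $P$ be a component of $B^-|_F$ meeting $G$. For large $m$, the Lelong numbers of these currents along $P$ exceed by at most $\epsilon$ the minimal multiplicity of $B^-|_G$ along any component of $P\cap G$. Minimal multiplicities are lower semicontinuous \cite{Bou04}, and $B^-|_F$ is rigid. Therefore $B^-|_G$ is rigid.

\smallskip\noindent\emph{Step 2: reduction to $\beta=0$.}
If $F$ is not uniruled, then $K_F$ is pseudo-effective \cite{Ou25}. The class $K_F+B^++\beta\equiv B^-$ contains only one positive current, so $B^+|_F=0$ and $\beta|_F=0$. Thus $g$ contracts the general fibers of $f$. After a modification, $\beta$ is the pull-back of a strongly semiample class on $Z$. The moduli part is the sum of this class and the moduli part for $\beta=0$, which is the class of an $\R$-line bundle. By Lemma \ref{l-semi}(3) we may assume that $\beta=0$.

\smallskip\noindent\emph{Step 3: splitting the fibers.}
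Let $\kappa$ be a K\"ahler class on $F$. By \cite[Theorems 1.1 and 1.5]{HX26}, $K_F+\epsilon\kappa$ has a K\"ahler log terminal model $F_0$. For small $\epsilon$ the contracted divisors are exactly the components of $B^-|_F$. So $F_0$ is klt and $K_{F_0}\equiv0$. By \cite{BGL22}, a quasi-\'etale cover of $F_0$ is a product of a torus, irreducible Calabi--Yau varieties and irreducible symplectic varieties. This cover corresponds to a finite index subgroup of $\pi_1(F\setminus\Supp B)$.

There are countably many such subgroups, so one of them works for a non-meager set of $z$. After base change by $X\to Z$, the fibration has a section not contained in $B$. After a further finite base change, the subgroup is monodromy invariant. It then defines a finite cover of $X$. Passing to this cover with the crepant boundary changes no thresholds. By Lemma \ref{l-bc} we may thus assume that a non-meager set of fibers are bimeromorphic to such products.

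Suppose that a non-meager set of these products have the form $P\times P'$, with both factors of positive dimension. As $P'$ is not uniruled, $X_z\dashrightarrow P'$ is almost holomorphic. So its general fibers deform in $X_z$ only to other fibers. The relative cycle space of $X/Z$ has countably many components, all compact and in class $\mathcal C$ \cite{Fjk78}. Hence one component $R$ contains such fibers covering a non-meager subset of $X$.

After a finite base change, the general fiber of $R\to Z$ is irreducible. For a non-meager set of $z$ it is then the family of fibers of $X_z\dashrightarrow P'$. So the universal cycle is bimeromorphic to $X$. After modifications we get $X\to R\to Z$. Here $X\to R$ is admissible, since a non-meager set of its fibers are bimeromorphic to $K$-trivial varieties with canonical singularities. We conclude by induction and Lemma \ref{l-tower}.

We are left with a single factor. If it is Calabi--Yau of dimension at least three, then $f$ is projective by \cite{CH24}, and we are done.

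\smallskip\noindent\emph{Step 4: tori and symplectic varieties.}
Over the smooth locus $Z^\circ$, let $\mathbb V=R^1f_*\mathbb Z$ in the torus case and $\mathbb V=R^2f_*\mathbb Z$ in the symplectic case, modulo torsion. A K\"ahler class of $X$ gives flat real polarizations. Cup product identifies $\det\mathbb V^{1,0}$, respectively a power of the line bundle $\mathbb V^{2,0}$, with $f_*K_{X/Z}$. It multiplies Hodge norms by a constant: the square of the factor is an eigenvalue of the flat endomorphism obtained by composing cup product with its adjoint.

Let $Q$ be the polarization of $\mathbb V_\R$. Flat bilinear forms are defined over $\Q$, so there is a flat rational form $Q'$ close to $Q$, with the same symmetry. The flat automorphism $u=(Q^{-1}Q')^{1/2}$ satisfies $Q'(x,y)=Q(ux,uy)$. Transporting the Hodge decomposition by $u^{-1}$, we obtain a rationally polarized integral variation with isometric Hodge bundles. Its period domain is Hermitian symmetric.

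After a finite base change the monodromy is neat. On every model of $Z$ with snc boundary, the period map extends to a morphism $p$ to the Baily--Borel compactification \cite{BB66,Bor72}. On $Z^\circ$ we have $f_*K_{X/Z}=p^*\lambda$ for an ample $\Q$-line bundle $\lambda$. The Hodge metric on $p^*\lambda$ is semipositive and has logarithmic growth \cite{Mum77}.

Normalize so that $B_Z=0$. On $Z^\circ$ the curvature of this metric is $\chi+dd^c\Phi$. Fact (I1) does not require projectivity, so both currents extend to $Z$ with no mass on the boundary. Hence $M_Z=p^*\lambda$ on every such model.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main} and Corollary \ref{c-kahler}]
Resolve $X$ and $Y$, and take the crepant boundary. Its negative part is exceptional over $X$, hence rigid on general fibers. So the resulting fibration is admissible, and $\bbeta^Y=\mathbf M$ is strongly semiample by Theorem \ref{t-adm}. Since $B\geq0$, we have $B_Y\geq0$. All thresholds are positive in the klt case and non-negative in the lc case, which gives the assertion on singularities.

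For the corollary, let $\kappa$ be a K\"ahler class on $Y$. For small $\epsilon$, the theorem applies to $\bbeta-\epsilon f^*\kappa$. On a resolution $Z$ of $Y$ we get $\bbeta^Y_Z=h^*\omega_W+\epsilon\kappa$. This class is K\"ahler on the normalized image of $Z$ in $W\times Y$.
\end{proof}

\section{Proof of Theorem \ref{t-ex}}

We use Grauert's surface. Let $C$ be a curve of genus at least two, and let $0\to K_C\to\mathcal E\to\OO_C\to0$ be a non-split extension. Let $\pi:Y=\mathbb P(\mathcal E)\to C$ and $\alpha=c_1(\OO(1))$. The quotient $\OO_C$ gives a section $C_0$, with $\OO(C_0)=\OO(1)\otimes\pi^*K_C^{-1}$. Thus $\OO(1)|_{C_0}$ is trivial, $C_0^2<0$, and $\alpha-\frac12C_0$ is ample. Koike \cite{Koi20} showed that on such a surface a first order obstruction prevents $\alpha$ from being semipositive. We show that the obstruction survives modifications, but disappears after ramification.

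\smallskip\noindent\emph{Step 1: modifications.}
Suppose that $\alpha$ has a smooth semipositive representative on a modification. Then $\OO(1)$ has a psh metric which is smooth outside a finite set and flat along $C_0$. Take local coordinates $(w,s)$ with $C_0=\{s=0\}$, and local frames $e_i$ extending a unit trivialization on $C_0$. Outside the finite set, the weights have the form
\[\varphi_i=2\operatorname{Re}(a_i(w)s)+O(|s|^2).\]
Since $\partial_w\partial_{\bar w}\varphi_i=0$ on $C_0$, semipositivity forces $a_i$ to be holomorphic.

On a small circle in the variable $w$ around an exceptional point, we have $\varphi_i\leq c|s|$. By the maximum principle in $w$, the same bound holds inside the circle. So $a_i$ is bounded, and extends. The frames $e^{a_is}e_i$ have weights $O(|s|^2)$ at general points, so they agree on $2C_0$. As $\pi_*\OO_{2C_0}(1)=\mathcal E$, this splits the extension, a contradiction.

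\smallskip\noindent\emph{Step 2: ramification.}
Choose a smooth form $\theta\in\alpha$ whose restriction to $C_0$ is zero. Choose a metric $h$ on $\OO(C_0)$ whose curvature is negative on $C_0$. Near $C_0$ put
\[\eta=\sqrt{-1}\,\big(|s|\,dw\wedge d\bar w+|s|^{-1}ds\wedge d\bar s\big).\]
We have $\theta\geq-c_1\eta$, since $\theta_{w\bar w}=O(|s|)$. The formula $dd^ce^u=e^u(dd^cu+du\wedge d^cu)$, with $u=\log|s|_h$, gives $dd^c|s|_h\geq c_2\eta$ with $c_2>0$. So $c|s|_h$ is $\theta$-psh near $C_0$ for $c\gg0$.

As $\alpha-\frac12C_0$ is ample, there is a $\theta$-psh function which is smooth off $C_0$ and has logarithmic poles along it. Add a large constant to it, and take the regularized maximum with $c|s|_h$. We obtain a $\theta$-psh function $\varphi$ on $Y$ which is smooth off $C_0$ and equals $c|s|_h$ near $C_0$.

By Kawamata's covering lemma \cite[Theorem 1-1-1]{KMM87}, there is a Galois cover $q:Y'\to Y$ with abelian group $G$, such that $Y'$ is smooth and $q^*C_0$ is divisible by two. Then $q^*|s|_h$ is smooth. So $q^*(\theta+dd^c\varphi)$ is a smooth, semipositive, $G$-invariant form.

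Let $G$ act freely by translations on an abelian variety $A$, and put $X=(A\times Y')/G$. The form descends to a smooth semipositive form $\beta\in f^*\alpha$, where $f:X\to Y$ is the projection. Write $K_{Y'}=q^*(K_Y+\Delta)$. Then
\[K_X+\beta\equiv f^*(K_Y+\Delta+\alpha).\]
The map $A\times Y'\to X$ is \'etale and $A\times Y'\to Y'$ is smooth. So on every model, the lc thresholds for $f$ are those of $(Y,\Delta)$. Hence the moduli part descends to $\alpha$, and Step 1 completes the proof.\qed

\end{document}
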